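\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\barK}{\overline{K}}
\newcommand{\red}{\rightsquigarrow}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\mdeg}{mdeg}

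\title{Codimension growth of the Lie algebras of Cartan type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{17B01, 17B66, 16R10}
\keywords{Lie algebras of vector fields, polynomial identities, PI-exponent, invariant differential operators}

\begin{document}

\begin{abstract}
Let $W_n$, $S_n$, $H_{2n}$ and $K_{2n+1}$ be the simple Lie algebras of polynomial vector fields of Cartan type. In this paper, we prove that each of them has a PI-exponent, and we compute it. In particular $\exp(W_n)=n(n+1)(1+1/n)^n$, so the classical upper bound is attained for every $n$. The exponent of $H_2$ is the fifth power of the golden ratio, and the exponent of a contact algebra is strictly smaller than the bound given by its grading.

For $W_n$ we go further and show that every nonzero T-ideal of the relatively free algebra contains all invariant differential operators, up to an exponentially small proportion. As a result, we obtain the exact asymptotics of the codimensions of $W_n$, and we show that every proper subvariety of the variety generated by $W_n$ has smaller exponential growth.
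\end{abstract}

\maketitle

\section{Introduction}

The identities of an algebra $L$ are measured by its \emph{codimensions}: $c_m(L)$ is the dimension of the space of multilinear polynomials of degree $m$ modulo those that vanish on $L$. The limit $\exp(L)=\lim c_m(L)^{1/m}$, when it exists, is the \emph{PI-exponent} of $L$. It exists and is an integer for associative PI-algebras \cite{GZ} and for finite-dimensional Lie algebras \cite{Zai}. For a finite-dimensional simple complex Lie algebra it is the dimension \cite{GRZ}, and for matrix algebras Regev found the exact asymptotics of $c_m$ \cite{Reg}. In infinite dimension the exponent of a Lie algebra need not be an integer \cite{ZM}.

The basic infinite-dimensional simple Lie algebras with identities are those of Cartan type: the algebras $W_n$, $S_n$, $H_{2n}$ and $K_{2n+1}$ of all, divergence-free, Hamiltonian and contact polynomial vector fields. Their codimensions are exponentially bounded, and the classical estimate for $W_n$ is $\limsup c_m(W_n)^{1/m}\le n(n+1)(1+1/n)^n$; see \cite{Raz,Mis90}.

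\begin{problem}\label{problem}
Do the Lie algebras of Cartan type have a PI-exponent, and what is it? In particular, is the classical estimate for $W_n$ attained?
\end{problem}

The case of $W_1$ is well understood: the exponent is $4$ \cite{KKM,Mol}, and every invariant operation on vector fields on the line is a Lie polynomial \cite{DMS}. For $W_2$, S.~S.~Mishchenko showed that the lower and upper exponents lie between $13.1$ and $13.5$ \cite{Mis11}. To our knowledge, the exponent has not been determined for any Lie algebra of Cartan type other than $W_1$. We solve Problem \ref{problem} for all four series, working over $\CC$.

\begin{theorem}\label{thm:exp}
The exponents of the Lie algebras of Cartan type exist, and they are
\begin{gather*}
\exp(W_n)=\min_{0<q<1}\frac{n}{q(1-q)^n}=n(n+1)\Bigl(1+\frac1n\Bigr)^n,\qquad
\exp(S_n)=\min_{0<q<1}\frac{n-q}{q(1-q)^n},\\
\exp(H_{2n})=\min_{0<q<1}\frac{(1-q)^{-2n}-1}{q^2},\qquad
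\exp(K_{2n+1})=\Bigl(1+\sqrt{1+\exp(H_{2n})}\Bigr)^2 .
\end{gather*}
\end{theorem}

For example, $\exp(W_2)=27/2$ and $\exp(H_2)=(11+5\sqrt5)/2$. For the first three series the answer is the minimum of the Hilbert series of the algebra. This fails for the contact series: $\exp(K_3)=20.04\ldots$, while the minimum of its Hilbert series is $20.41\ldots$.

Let us explain the strategy. It comes from the work of Pham \cite{Pha} and Pham and Timmins \cite{PT} on the enveloping algebra of $W_1$. They place a badly behaved homomorphic image of that algebra inside a tractable algebra. The image contains a nonzero ideal of the larger algebra, so the two have a common localization, and a stabilization argument controls what localizing forgets. We use the same plan with Lie polynomials as the small algebra and invariant differential operators as the large one. We localize at the determinant of a frame of vector fields. The denominators this introduces grow linearly with the degree, which by itself would change the exponent. Our main new tool, Proposition \ref{prop:catalyst}, shows that a bounded number of frames can be used and regenerated indefinitely.

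Let $\cN_m$ be the space of $m$-linear differential operators on vector fields in $n$ variables, with values in vector fields, that commute with changes of coordinates. For a T-ideal $I$ of the free Lie algebra, let $\bar I_m\subseteq\cN_m$ be the space of operators defined by its multilinear elements of degree $m$. Put $E_n=n(n+1)(1+1/n)^n$.

\begin{theorem}\label{thm:big}
If a T-ideal $I$ contains a polynomial that is not an identity of $W_n$, then $\limsup\,(\dim \cN_m/\bar I_m)^{1/m}<E_n$.
\end{theorem}

Counting invariant operators, we deduce the analogue of Regev's formula.

\begin{theorem}\label{thm:asym}
For all $n\ge1$ we have $c_m(W_n)\sim C_n\, m^{-n^2/2}E_n^{\,m}$ as $m\to\infty$, where
\[
C_n=\frac{n^{n^2+1}\;1!\,2!\cdots(n-1)!}{(2\pi)^{n/2}\,(n+1)^{3/2}\,(2n+1)^{(n^2-1)/2}}\;\prod_{j\ge1}\bigl(1-(n+1)^{-j}\bigr)^{n\binom{n+j}{n-1}} .
\]
\end{theorem}

Another consequence resembles the theorem of Iyudu and Sierra \cite{IS} that the enveloping algebra of the Witt algebra has just infinite growth.

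\begin{corollary}\label{cor:minimal}
Every proper subvariety $\mathcal V$ of the variety generated by $W_n$ satisfies $\limsup c_m(\mathcal V)^{1/m}<E_n$. In contrast, for $n\ge1$ the variety generated by $K_{2n+1}$ has a proper subvariety with the same exponent.
\end{corollary}

The use of alternating sets of variables and of central polynomials goes back to Razmyslov \cite{Raz}, and it underlies the finite-dimensional results of \cite{GRZ,Zai}. Our count of invariant operators is modelled on the freeness of tensor modules found for $n=1$ by Feigin and Fuchs \cite{FF}.

\medskip

The paper is arranged as follows. Section \ref{sec:prelim} fixes notation, introduces a degeneration of the contact algebra and proves the upper bounds. Section \ref{sec:exp} proves the lower bounds and hence Theorem \ref{thm:exp}. In Section \ref{sec:big} we compare Lie polynomials with invariant operators and prove Theorem \ref{thm:big}. Section \ref{sec:asym} contains the proofs of Theorem \ref{thm:asym} and Corollary \ref{cor:minimal}.

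\section{Preliminaries}\label{sec:prelim}

All vector spaces are over $\CC$. The algebras of Cartan type are defined over $\mathbb Q$, so their codimensions are the same over every field of characteristic zero.

\subsection{Codimensions}
Let $F$ be the free Lie algebra on $x_1,x_2,\dots$. A \emph{T-ideal} is an ideal of $F$ stable under all endomorphisms, and it is determined by its multilinear elements. If $L$ has zero center, then $c_{m+1}(L)\ge c_m(L)$, because $f\mapsto[f,x_{m+1}]$ is injective modulo identities. The values of a multilinear polynomial on $L$ span an ideal. So if $L$ is simple, they span $0$ or $L$.

For a partition $\lambda$ of $m$, let $[\lambda]$ be the corresponding irreducible representation of the symmetric group $\mathfrak S_m$. Write $\Ent(\pi)=-\sum\pi_i\log\pi_i$ for the entropy of a probability vector $\pi$. Young's rule and the Frobenius dimension formula give
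\begin{equation}\label{eq:entropy}
\dim[\lambda]\le e^{m\Ent(\lambda/m)},\qquad \lim_{k\to\infty}(\dim[k\lambda])^{1/km}=e^{\Ent(\lambda/m)} .
\end{equation}

\subsection{The Lie algebras of Cartan type}
Let $W_n$ be the Lie algebra of derivations of $\CC[t_1,\dots,t_n]$, graded by $\deg t^\alpha\partial_i=|\alpha|-1$. For $n\ge2$, let $S_n\subset W_n$ consist of the fields of divergence zero. Let $H_{2n}=\CC[z_1,\dots,z_{2n}]/\CC$ with the standard Poisson bracket $\{\,,\}$, graded by $\deg z^\alpha=|\alpha|-2$. The Hilbert series of these three algebras are the functions minimized in Theorem \ref{thm:exp}.

The contact algebra is $K_{2n+1}=\CC[t,z_1,\dots,z_{2n}]$ with the bracket
\[
[f,g]=(2f-\mathsf Ef)\,\partial_tg-\partial_tf\,(2g-\mathsf Eg)+\{f,g\},\qquad \mathsf E=\textstyle\sum z_i\partial_{z_i}.
\]
All four algebras are simple. We give the monomials of $K_{2n+1}$ the bidegrees
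\[
\mdeg t^a=(a-1,0),\qquad \mdeg t^az^\alpha=(a,|\alpha|-2)\quad(\alpha\ne0).
\]

\begin{lemma}\label{lem:bidegree}
The bracket of monomials of bidegrees $\beta$ and $\beta'$ is a combination of monomials of bidegree $\beta+\beta'$ or $\beta+\beta'+(-1,2)$.
\end{lemma}
\begin{proof}
The bracket $[t^az^\alpha,t^bz^\gamma]$ is the sum of $t^{a+b}\{z^\alpha,z^\gamma\}$ and a multiple of $t^{a+b-1}z^{\alpha+\gamma}$. The first term has bidegree $\beta+\beta'$ unless $|\alpha|=|\gamma|=1$. The second has bidegree $\beta+\beta'$ if $\alpha=0$ or $\gamma=0$. In the remaining cases the bidegree is $\beta+\beta'+(-1,2)$.
\end{proof}

\begin{definition}
Let $\barK_{2n+1}$ be the bigraded Lie algebra obtained by keeping only the terms of bidegree $\beta+\beta'$.
\end{definition}

This is the associated graded algebra of $K_{2n+1}$ for the decreasing filtration by the second coordinate of the bidegree. Hence it satisfies all multilinear identities of $K_{2n+1}$. The monomials with $\alpha\neq0$ span an ideal isomorphic to $\CC[t]\otimes H_{2n}$, and the quotient is $W_1$. The Hilbert series of $\barK_{2n+1}$ is
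\begin{equation}\label{eq:chiK}
\chi(u,q)=\frac{u^{-1}+\chi_{H_{2n}}(q)}{1-u}=\frac1u+\frac{1+\chi_{H_{2n}}(q)}{1-u},
\end{equation}
where $\chi_{H_{2n}}$ is the Hilbert series of $H_{2n}$. If $h=\min\chi_{H_{2n}}$, then the minimum of \eqref{eq:chiK} is $(1+\sqrt{1+h})^2$, attained at $u=(1+\sqrt{1+h})^{-1}$.

\begin{notation}\label{not:L}
Let $L$ be one of $W_n$, $S_n$, $H_{2n}$, $\barK_{2n+1}$. It is graded by $\ZZ^s$, where $s=2$ for $\barK_{2n+1}$ and $s=1$ otherwise. We write $\mdeg$ for this multidegree, $\chi_L$ for the Hilbert series, and $L_j$ for the part on which the coordinates of $\mdeg$ add up to $j$. Put $T=L_{-1}$. If $s=1$, let $T_1=T$. If $s=2$, then $T=T_1\oplus T_2$, where $T_1=\CC1$ and $T_2$ is spanned by the $z_i$. Let $G$ be $SL_n$ for the first two algebras and $Sp_{2n}$ for the other two. It acts on $L$ by graded automorphisms.
\end{notation}

\begin{lemma}\label{lem:props}
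We have $L_j=0$ for $j<-1$, and the following hold.
\begin{enumerate}
\item For $e\in L_j$ let $\hat e(y_0\otimes\dots\otimes y_j)=\ad y_0\cdots\ad y_j(e)$. Then $e\mapsto\hat e$ is an embedding $L_j\to\Hom(T^{\otimes(j+1)},T)$.
\item The $T_i$ are irreducible and pairwise nonisomorphic $G$-modules.
\item There is $y_0\in T$ such that $\ad y_0$ is not nilpotent and every linear map $T\to\CC y_0$ lies in the associative algebra generated by $\ad L_0|_T$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (2) is clear. For $s=1$, the space $T$ acts by partial derivatives, which gives (1), and Burnside's theorem gives (3) with any $y_0\ne0$.

Let $s=2$. An element commuting with $1$ does not involve $t$. If it also commutes with all $z_i$, it lies in $T$. This gives (1). For (3) take $y_0=z_1$. The quadratic polynomials in $z$ kill $T_1$ and generate $\End(T_2)$, while $\ad(tz_i)$ kills $T_2$ and sends $1$ to $-2z_i$. So the algebra contains $\Hom(T,T_2)$.
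\end{proof}

\subsection{Upper bounds}

\begin{proposition}\label{prop:upper}
For each Lie algebra of Cartan type, $\limsup c_m^{1/m}$ is at most the number in Theorem \ref{thm:exp}.
\end{proposition}
\begin{proof}
Let $L$ be $W_n$, $S_n$ or $H_{2n}$. By simplicity, a multilinear polynomial is determined modulo identities by the map $(L^{\otimes m})_{-1}\to T$ that it induces. So $c_m(L)\le(\dim T)\,q\,\chi_L(q)^m$ for $0<q<1$.

Similarly, a multilinear polynomial on $K_{2n+1}$ is determined by the coefficient of $1$ in its values on monomials. By Lemma \ref{lem:bidegree}, this coefficient vanishes unless the bidegrees of the arguments add up to $(-1,0)+k(1,-2)$ with $k\ge0$. If $u\ge q^2$, each such tuple of monomials contributes $u^{-1}(u/q^2)^k\ge u^{-1}$ to $\chi(u,q)^m$. Hence $c_m(K_{2n+1})\le u\,\chi(u,q)^m$.

It remains to check that $u\geq q^2$ at the minimum of \eqref{eq:chiK}. Put $Y=(1-q)^{-2n}$, so that $h=(Y-1)/q^2$. The inequality $u>q^2$ is equivalent to $Y<q^{-2}-1$. The equation for the critical point is $Y-1=nqY/(1-q)$, which forces $q<1/(n+1)$ and $Y<(1+1/n)^{2n}$. For $n\ge2$ we get $Y<8<q^{-2}-1$. For $n=1$ we have $q=(3-\sqrt5)/2$ and $Y<4<q^{-2}-1$.
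\end{proof}

The Hilbert series of $K_{2n+1}$ in its usual grading is $\chi(q^2,q)$. Since $u>q^2$ at the unique minimum of \eqref{eq:chiK}, the bound just proved is strictly better than the one given by that grading.

\section{The exponents of $W_n$, $S_n$, $H_{2n}$ and $K_{2n+1}$}\label{sec:exp}

The aim of this section is to prove the following lower bound. Throughout, $L$ is as in Notation \ref{not:L}.

\begin{theorem}\label{thm:lower}
We have $\liminf c_m(L)^{1/m}\ge\min\chi_L$.
\end{theorem}

We need Lie polynomials that do not vanish on long tensor products of exterior products. To build them we allow operations with several outputs.

\begin{definition}
A \emph{Lie operation} $L^{\otimes k}\to L^{\otimes l}$ is a linear combination of composites of permutations of the factors and of maps replacing two adjacent factors by their bracket. We write $a\red b$ if some Lie operation sends $a$ to $b$.
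\end{definition}

Lie operations preserve multidegree and commute with $G$. Those with $l=1$ are given by multilinear Lie polynomials. The relation $\red$ is transitive, and $a\red b$ implies $a\otimes c\red b\otimes c$.

A \emph{block} is a finite sum $B$ of multihomogeneous components of $L$. Choose a homogeneous basis $e_1,\dots,e_D$ of $B$, consisting of monomials if $s=2$, and put
\[
\omega_B=\sum_{\sigma\in\mathfrak S_D}\operatorname{sgn}(\sigma)\,e_{\sigma(1)}\otimes\dots\otimes e_{\sigma(D)}.
\]
This tensor is $G$-invariant. A tensor in $T^{\otimes k}$ has \emph{content} $\mathbf c\in\ZZ_{\ge0}^s$ if it is homogeneous of multidegree $-\mathbf c$. A \emph{frame} is a tensor of the form $\omega_T^{\otimes k}\otimes\omega_{T_i}^{\otimes l}$, up to the order of the factors. Tensor powers of frames are frames, and every $\mathbf c$ with $\dim T_i\mid c_i$ for all $i$ is the content of a frame.

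For a frame $v$, let $v^*$ be the tensor built in the same way from the dual basis. If $u$ is a tensor in a tensor power of $T$ with the same content as $v$, then
\begin{equation}\label{eq:project}
u\red\langle v^*,u\rangle\, v .
\end{equation}
Indeed, antisymmetrize $u$ over each of the $k+l$ groups of factors. The first $k$ groups become multiples of $\omega_T$. By content, all remaining factors then lie in $T_i$, so the other groups become multiples of $\omega_{T_i}$.

Let $\Omega=\omega_{B_1}\otimes\dots\otimes\omega_{B_k}$ be a product over blocks. If $s=1$, let $\mathbf b(\Omega)=\sum\dim B_i$. If $s=2$, let $\mathbf b(\Omega)=(b_1,b_2)$, where $b_1$ counts the basis monomials of the $B_i$ that are powers of $t$ and $b_2$ counts the others. The next proposition is the key step.

\begin{proposition}\label{prop:catalyst}
Let $v$ and $v'$ be frames of contents $\mathbf b(\Omega)+\mdeg\Omega$ and $\mathbf b(\Omega)$. Then
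\[
\Omega^{\otimes r}\otimes v^{\otimes r}\red (v')^{\otimes r}\qquad\text{for some } r\ge1 .
\]
\end{proposition}
\begin{proof}
Let $v\in T^{\otimes a}$ and $v'\in T^{\otimes b}$. In each $\omega_{B_i}$, with basis $e_1,\dots,e_D$ and $e_l\in L_{j_l}$, bracket the $l$th factor successively with $j_l+1$ elements of $T$. This uses $a$ elements of $T$ in total. We obtain a Lie operation sending $\Omega\otimes y$ to $\theta(y)$ for all $y\in T^{\otimes a}$.

A term indexed by $\sigma$ survives only if $j_{\sigma(l)}\ge j_l$ for all $l$, that is, only if $\sigma$ preserves degrees. Hence $\theta$ is a $G$-equivariant map $T^{\otimes a}\to T^{\otimes b}$. It is the tensor product, over all $i$ and $j$, of the exterior products of the maps $\hat e$, where $e$ runs over the basis of $B_i\cap L_j$.

We claim that the component of $\theta$ from the content of $v$ to the content of $v'$ is nonzero. For $s=1$ this follows from Lemma \ref{lem:props}(1). Let $s=2$. If $e$ is not a power of $t$, then $\hat e$ takes values in $T_2$. If $e=t^{j+1}$, then $\hat e$ has a nonzero component with values in $T_1$. Replacing $\hat e$ by this component keeps each family linearly independent. The resulting product is the component of $\theta$ with output content $\mathbf b(\Omega)$. By homogeneity its input content is $\mathbf b(\Omega)+\mdeg\Omega$, which proves the claim.

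Now let $T'$ be a second copy of $T$ and let $\Gamma=GL(T)\times GL(T')$. Consider
\[
\Xi=\theta\otimes v\otimes (v')^*\in\Hom(T^{\otimes a},T'^{\otimes b})\otimes T^{\otimes a}\otimes(T'^*)^{\otimes b}.
\]
We show that $0\notin\overline{\Gamma\Xi}$, by the argument behind Luna's criterion \cite{Lun}. The vector $\Xi$ is fixed by the diagonal copy of $G$. By Lemma \ref{lem:props}(2), the centralizer $Z$ of $G$ in $\Gamma$ is the torus that scales the summands of $T$ and $T'$. By the claim, $\Xi$ has a nonzero component of $Z$-weight zero, so $0\notin\overline{Z\Xi}$.

Give $T$ and $T'$ a Hermitian form invariant under a maximal compact subgroup $G_c$ of $G$. Let $\Xi'\neq0$ have minimal norm in $\overline{Z\Xi}$. It is fixed by $G$. The differential at the identity of $\gamma\mapsto\|\gamma\Xi'\|^2$ is a $G_c$-invariant real linear form on $\operatorname{Lie}\Gamma$. It vanishes on the space of invariants $\operatorname{Lie}Z$, and therefore it is zero. By the Kempf--Ness theorem \cite{KN}, a vector at which the norm function on its orbit is critical has a closed orbit. So some homogeneous $\Gamma$-invariant polynomial of degree $r\ge1$ is nonzero at $\Xi'$, and hence at $\Xi$.

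By the first fundamental theorem for general linear groups, there are permutations $\sigma,\tau$ such that $u=\tau\theta^{\otimes r}\sigma(v^{\otimes r})$ pairs nontrivially with $((v')^*)^{\otimes r}$. We have $\Omega^{\otimes r}\otimes v^{\otimes r}\red u$, and $u$ has the content of $(v')^{\otimes r}$. Now apply \eqref{eq:project}.
\end{proof}

\begin{lemma}\label{lem:merge}
For every nonzero $v\in T^{\otimes N}$ there is a tensor $u$ such that $v\otimes u\red e$ for some nonzero $e\in L$.
\end{lemma}
\begin{proof}
Choose $\phi_i\in T^*$ with $\langle\phi_1\otimes\dots\otimes\phi_N,v\rangle\ne0$. Take $y_0$ as in Lemma \ref{lem:props}(3), and $x\in L$ with $(\ad y_0)^Nx\ne0$. Put $A_i(y)=\phi_i(y)y_0$. The map $y_1\otimes\dots\otimes y_N\mapsto\ad(A_1y_1)\cdots\ad(A_Ny_N)x$ is nonzero at $v$. Expand each $A_i$ as a combination of products of elements of $\ad L_0$. Some term of the expansion is nonzero at $v$, and it is a Lie monomial evaluated at $v\otimes u$ for a pure tensor $u$.
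\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $\chi_L$ attain its minimum $E$ at the point $x$. Give each basis element of multidegree $\beta$ the probability $x^\beta/E$. Since $x$ is a critical point, the mean multidegree is zero. The entropy is therefore $\log E$.

Fix $\varepsilon>0$. Replace the probabilities outside $T$ by nearby rational ones with finite support, still depending only on $\beta$. Then adjust the probabilities on the $T_i$ so that the mean is again zero, and clear denominators. We get integers $\ell_\beta\ge0$, almost all zero and all divisible by every $\dim T_i$, with $\sum\ell_\beta(\dim L_\beta)\beta=0$. Let $\lambda$ be the partition with $\dim L_\beta$ rows of length $\ell_\beta$ for each $\beta$. If the approximation is good enough, then $\Ent(\lambda/|\lambda|)>\log E-\varepsilon$.

Let $B_i=\bigoplus_{\ell_\beta\ge i}L_\beta$ and $\Omega=\omega_{B_1}\otimes\omega_{B_2}\otimes\cdots$. Then $\mdeg\Omega=0$. By Proposition \ref{prop:catalyst} there are $r$ and a frame $v$ with $\Omega^{\otimes r}\otimes v\red v$. Iterating this and using Lemma \ref{lem:merge}, we obtain
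\[
\Omega^{\otimes rk}\otimes v\otimes u\red v\otimes u\red e\ne0\qquad\text{for all } k\ge1,
\]
where $v$ and $u$ do not depend on $k$.

Put $m=rk|\lambda|$, and let $m_0$ be the number of factors of $v\otimes u$. The blocks $B_i$ are nested, so $\Omega^{\otimes rk}$ is a highest weight vector of weight $rk\lambda$ for $GL(B_1)$. It therefore generates an $\mathfrak S_m$-module $Y\cong[rk\lambda]$. Choose $\phi\in L^*$ with $\phi(e)\ne0$, and send a multilinear polynomial $f$ of degree $m+m_0$ to the linear form $y\mapsto\phi f(y\otimes v\otimes u)$ on $Y$. This map kills identities, is $\mathfrak S_m$-equivariant and is nonzero. So it is onto $Y^*$, and $c_{m+m_0}(L)\ge\dim[rk\lambda]$. As $L$ has zero center, its codimensions are nondecreasing. By \eqref{eq:entropy}, $\liminf c_m(L)^{1/m}\ge Ee^{-\varepsilon}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
Combine Proposition \ref{prop:upper} and Theorem \ref{thm:lower}. For the contact algebra use $c_m(K_{2n+1})\ge c_m(\barK_{2n+1})$. For $W_n$ the minimum is at $q=1/(n+1)$.
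\end{proof}

\section{T-ideals and invariant operators on $W_n$}\label{sec:big}

In this section we prove Theorem \ref{thm:big}. Subsection \ref{sub:loc} shows that Lie polynomials and invariant operators have the same localization. Subsection \ref{sub:ideal} shows that T-ideals are large. Subsection \ref{sub:typical} removes the denominators for all partitions near a limit shape.

From now on $\g=W_n$ and $\n=\bigoplus_{j\ge1}\g_j$, and we identify $T$ with $\g/\g_{\ge0}$. Choose a homogeneous basis $e_1,e_2,\dots$ of $\g$ with degrees $d_1\le d_2\le\cdots$.

\subsection{Localization}\label{sub:loc}
Let $R$ be the polynomial ring in the coordinates of generic vector fields $x_1,x_2,\dots$ in this basis. It is graded by polynomial \emph{degree} and by \emph{weight}, where the coefficient of $e_i$ has weight $d_i$. Substituting Lie polynomials for the $x_i$ gives weight-preserving endomorphisms of $R$.

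Let $\cS\subset R$ be the ring of invariants of $\mathfrak{sl}_n\oplus\n$. The weights occurring in $\cS$ are multiples of $n$. Let $\cN\subset R\otimes T$ be the space of $\g_{\ge0}$-equivariant polynomial maps. Its elements have weight $-1$. Its multilinear part is
\[
\cN_m=\Hom_{\g_{\ge0}}(\g^{\otimes m},T),
\]
the space of the introduction, with each operator recorded by its value at the origin.

For $f\in F$, let $\bar f\in\cN$ be the value of $f(x_1,x_2,\dots)$ at the origin. By translation invariance, $\bar f=0$ if and only if $f$ is an identity of $\g$. We write $\bar I$ for the image of $I\subseteq F$.

\begin{definition}
Let $\cM_N$ be the span of the products of $N$ determinants $\det(\bar f_1,\dots,\bar f_n)$ with $f_i\in F$. It has weight $-nN$, and $\cM=\bigoplus_{N\ge0}\cM_N$ is a subalgebra of $\cS$.

For $j\ge-1$ put $D_j=\dim\g/\g_{>j}$. The \emph{Wronskian} $\Delta_j\in\cS$ is the determinant of the images of $x_1,\dots,x_{D_j}$ in $\g/\g_{>j}$. Its weight is $w_j=d_1+\dots+d_{D_j}$. We write $\delta=\Delta_{-1}\in\cM_1$.
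\end{definition}

Note that $w_{-1}=w_0=-n$, that $w_1\ge0$, and that $w_j>0$ for $j\ge2$. We will use the following observation twice:
\begin{equation}\label{eq:minor}
\parbox{0.85\textwidth}{a minor of size $i$ in the coordinates of $x_1,\dots,x_i$ has weight at least $d_1+\dots+d_i$, and for $i=D_j$ equality holds only for $\pm\Delta_j$.}
\end{equation}

\begin{proposition}\label{prop:loc}
There is a ring homomorphism $\rho\colon R\to\cM[\delta^{-1}]$ such that
\begin{enumerate}
\item if $\phi\in R$ has degree $k$ and weight $w$, then $\delta^{2k+w}\rho(\phi)\in\cM$;
\item if $\kappa\in\cS$ has weight $w$, then $\rho(\kappa)=\kappa\,\delta^{w/n}$.
\end{enumerate}
In particular $\cS[\delta^{-1}]=\cM[\delta^{-1}]$, and $\delta^{2k+2|w|}\kappa\in\cM$ if $\kappa\in\cS$ has degree $k$ and weight $w$.
\end{proposition}
\begin{proof}
Suppose that $\delta\ne0$. For small $a\in\CC^n$ put $X_a=\sum_{i\le n}a_ix_i$, let $\varphi_\tau$ be the flow of $X_a$, and let $\psi(a)=\varphi_1(0)$. Then $\psi$ is a local coordinate system. Let $x^\sharp=\psi^*x$, and define $\rho(\phi)=\phi(x_1^\sharp,x_2^\sharp,\dots)$.

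We have $\varphi_\tau^*x=e^{\tau\ad X_a}x$, and $d\psi_a(b)=(\varphi_1)_*\int_0^1(\varphi_\tau^*X_b)(0)\,d\tau$. Therefore
\[
x^\sharp(a)=J(a)^{-1}\bigl(e^{\ad X_a}x\bigr)(0),\qquad\text{where}\quad J(a)b=\Bigl(\frac{e^{\ad X_a}-1}{\ad X_a}X_b\Bigr)(0).
\]
The matrix $J(0)$ has columns $\bar x_1,\dots,\bar x_n$. By Cramer's rule, the Taylor coefficients of $J(0)^{-1}J(a)$ and of $J(0)^{-1}(e^{\ad X_a}x)(0)$ have entries in $\delta^{-1}\cM_1$. Expanding the inverse as a geometric series, we see that a Taylor coefficient of $x^\sharp$ of order $j+1$ lies in $\delta^{-(j+2)}\cM_{j+2}$. These coefficients are the images of the coordinates of weight $j$, and (1) follows.

The function $\kappa\delta^{w/n}$ in (2) has weight zero, so it is invariant under $\g_{\ge0}$. It is then invariant under the connected group of jets of coordinate changes fixing the origin. We may evaluate it in the coordinates $\psi$, in which $\delta=1$.
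\end{proof}

The next statement is our substitute for stabilization. Once enough determinants are present, Wronskians can be absorbed with no further denominators.

\begin{proposition}\label{prop:absorb}
For each $j\ge0$ there are $r_j,N_j\ge1$ such that
\[
\Delta_j^{r_j}\cM_N\subseteq\cM_{N-r_jw_j/n}\qquad\text{for all } N\ge N_j .
\]
\end{proposition}
\begin{proof}
Write $D=D_j$ and $w=w_j$, and let $B=\g_{-1}\oplus\dots\oplus\g_j$. Proposition \ref{prop:catalyst} with $\Omega=\omega_B^{\otimes n}$ gives $r$ such that
\[
\omega_B^{\otimes nr}\otimes\omega_T^{\otimes a}\red\omega_T^{\otimes rD},\qquad a=r(D+w).
\]
Let $y_1,\dots,y_n$ be further variables. Apply the same Lie operation to the generic tensor $(x_1\wedge\dots\wedge x_D)^{\otimes nr}\otimes(y_1\wedge\dots\wedge y_n)^{\otimes a}$. Evaluate all outputs at the origin and take the product of the determinants of the $rD$ groups. We get a nonzero $\Theta\in\cM_{rD}$.

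The function $\Theta$ is invariant under $SL_D$ acting on the $x_i$ and under $SL_n$ acting on the $y_i$. So it is a combination of products of $nr$ maximal minors in the $x_i$ and $a$ maximal minors in the $y_i$. Its weight is $-nrD=nrw-na$. By \eqref{eq:minor}, $\Theta$ is a nonzero multiple of $\Delta_j^{nr}\det(\bar y_1,\dots,\bar y_n)^a$.

The space $\cM_{rD}$ is stable under substitutions. Under linear substitutions of new variables for the $y_i$, the function $\det(\bar y_1,\dots,\bar y_n)^a$ spans the whole degree $a$ part of the Pl\"ucker algebra, since that part is irreducible. So we may replace it by a product of $a$ determinants in disjoint variables, and then substitute Lie polynomials. Thus $\Delta_j^{nr}\cM_a\subseteq\cM_{rD}$, and we take $r_j=nr$ and $N_j=a$.
\end{proof}

\subsection{T-ideals are large}\label{sub:ideal}
We use two classical results. The first is the existence of a multilinear central polynomial for $n\times n$ matrices \cite{For,Raz}. The second is Razmyslov's theorem \cite[Theorem 12.1]{Raz}, also used in \cite{GRZ}: \emph{if $\mathfrak s$ is a simple Lie algebra of dimension $d$, there is a multilinear associative polynomial $P$ in finitely many disjoint sets of $d$ variables, alternating in each set, that takes a nonzero scalar value on $\ad\mathfrak s$.} Central polynomials for $W_n$ also go back to \cite{Raz}. We derive the form that we need.

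\begin{lemma}\label{lem:central}
There is a nonzero multilinear $\kappa=\kappa(u_1,\dots,u_k)\in\cS$ of weight $n$ such that $\kappa\cdot\det(\bar y_1,\dots,\bar y_n)\,\bar z=\bar\Psi$ for a multilinear Lie polynomial $\Psi(u_1,\dots,u_k,y_1,\dots,y_n,z)$.
\end{lemma}
\begin{proof}
The projective vector fields form a subalgebra $\mathfrak s\cong\mathfrak{sl}_{n+1}$ of $\g$ that contains $T$ and has dimension $d=n^2+2n$. Take $P$ as above. Any $d$ linearly independent homogeneous elements of $\g$ have total degree at least $-n+0+n=0$. Hence $P(\ad u)$ preserves $\g_{\ge0}$ for every tuple $u$ in $\g$, and it induces an operator $A(u)\in\End(T)$.

The $A(u)$ span a $GL_n$-submodule of $\End(T)$ containing the identity. This is either the scalars or all of $\End(T)$. In the second case, substitute copies of $P$ in disjoint variables into a central polynomial for matrices. In both cases we obtain a multilinear Lie polynomial $\Phi(u,z)$ with $\bar\Phi=c(u)\bar z$ and $c\ne0$. By translation invariance $\Phi(u,z)=\tilde c(u)\,z$, where $\tilde c$ is a nonzero multilinear differential operator with constant coefficients and values in functions.

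Now $[y,\Phi(u,z)]-\Phi(u,[y,z])=y(\tilde c(u))\,z$. Composing $n$ such operators in disjoint variables $u^{(1)},\dots,u^{(n)}$ and alternating in the $y$'s, we get $\Psi$ with
\[
\kappa=\det\bigl(\partial_i\tilde c(u^{(l)})(0)\bigr)_{i,l}.
\]
The operator $\partial_i\tilde c$ is nonzero, because its symbol is the symbol of $\tilde c$ times a nonzero linear form. So the covectors $d\tilde c(u)(0)$ span a nonzero $GL_n$-submodule of $T^*$, which must be $T^*$. Thus $\kappa\ne0$. Its invariance and weight follow from $\bar\Psi\in\cN$.
\end{proof}

\begin{proposition}\label{prop:ideal}
Let $I$ be a T-ideal with $\bar I\ne0$, and let $N\ge1$. There is a subspace $\cU\subset\cS$ of weight $nN$ with the following properties.
\begin{enumerate}
\item $\cU\cM_N\bar F\subseteq\bar I$.
\item $\delta^a\Delta_{j_0}^b\in\cU\cM$ for some $j_0\ge3$ and $a,b\ge1$ with $r_{j_0}\mid b$.
\end{enumerate}
\end{proposition}
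\begin{proof}
Let $\cU$ be spanned by the products $\kappa(u^{(0)})\cdots\kappa(u^{(N)})\det(\bar g_1,\dots,\bar g_n)$, where the $u^{(i)}$ are tuples in $F$ and $g_i\in I$. It is stable under substitutions. It is nonzero, because the values of a nonzero multilinear element of $\bar I$ span $T$.

Lemma \ref{lem:central} gives $\kappa(u)\cM_1\bar I\subseteq\bar I$. Cramer's rule gives $\det(\bar g_1,\dots,\bar g_n)\bar F\subseteq\cM_1\bar I$. Together these prove (1).

Take a nonzero element of $\cU$, and choose $j_0\ge3$ so that it involves only coordinates of weight at most $j_0$. Substitute linear combinations of $x_1,\dots,x_{D_{j_0}}$ for its variables in all possible ways. The resulting elements of $\cU$ have no common zero at which $\Delta_{j_0}\ne0$, since at such a point these fields span $\g/\g_{>j_0}$. By the Nullstellensatz, $\Delta_{j_0}^b=\sum\phi_i\kappa_i$ with $\phi_i\in R$ and $\kappa_i\in\cU$, and we may assume that $r_{j_0}\mid b$. Apply $\rho$ and clear denominators to get (2).
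\end{proof}

\subsection{Typical partitions}\label{sub:typical}
Put $q=1/(n+1)$, $E=E_n=\chi_\g(q)$ and $p_i=q^{d_i}/E$. Then $\sum p_i=1$ and $\sum p_id_i=0$. The spaces $\bar I\subseteq\cN$ are polynomial representations of the group of linear substitutions of the $x_i$. The multiplicity of $[\lambda]$ in the multilinear part of either one is the dimension of its space of highest weight vectors of weight $\lambda$.

\begin{theorem}\label{thm:typical}
Let $I$ be a T-ideal with $\bar I\ne0$. There is $\eta>0$ such that, for all large $m$ and all partitions $\lambda$ of $m$ with $\sum_i|\lambda_i/m-p_i|<\eta$, the $[\lambda]$-isotypic components of $\bar I_m$ and $\cN_m$ are equal.
\end{theorem}
\begin{proof}
Apply Proposition \ref{prop:ideal} with $N=N_2$. Let $f\in\cN$ be a nonzero highest weight vector of weight $\lambda$. We must show that $f\in\bar I$.

\emph{Step 1: $f$ is nearly a product of Wronskians.} By the first fundamental theorem for the unitriangular group, each component of $f$ is a combination of products of minors. Each product has $\lambda_i-\lambda_{i+1}$ minors of size $i$ in the coordinates of $x_1,\dots,x_i$, for every $i$, and has total weight $-1$. Put
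\[
\sigma=-1-\sum\lambda_id_i,\qquad a_j=\lambda_{D_j}-\lambda_{D_j+1}.
\]
By \eqref{eq:minor}, $\sigma\ge0$, and at most $\sigma$ minors in a product have more than the least possible weight. Hence $f$ is divisible by $\prod_j\Delta_j^{\max(a_j-\sigma,0)}$.

Put $\alpha_j=(1-q)q^j/E$, so that $|a_j-\alpha_jm|\le\eta m$. Summation by parts gives $\sum D_j\alpha_j=1$ and $\sum w_j\alpha_j=0$. For an integer $J\ge j_0$ put $\tau_J=\sum_{i>D_J}p_id_i$. Then
\[
\sigma\le-\sum_{i\le D_J}\lambda_id_i\le(\tau_J+J\eta)m .
\]
So we can write
\[
f=f'\prod_{j=-1}^J\Delta_j^{b_j},\qquad |b_j-\alpha_jm|\le\bigl(\tau_J+(J+1)\eta\bigr)m+O(1),
\]
with $b_j\ge0$, and with $r_j\mid b_j$ for $j\ge0$.

Fix $\varepsilon=\alpha_{-1}/20$. The numbers $D_j$ and $w_j$ grow polynomially, while $\alpha_j$ and $\tau_J$ decay exponentially. Choose first $J$ large, then $\eta$ small, and then $m$ large. Then the degree $m-\sum D_jb_j$ and the weight $-1-\sum w_jb_j$ of $f'$ are at most $\varepsilon m$ in absolute value. Moreover $b_j\ge\alpha_jm/2$ for $j\in\{-1,2,j_0\}$.

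\emph{Step 2: clearing the denominators of $f'$.} The map $f'$ is equivariant under $\mathfrak{sl}_n\oplus\n$. By Cramer's rule, $\delta f'=\sum_{i\le n}\kappa_i\bar x_i$ with $\kappa_i=\det(\bar x_1,\dots,f',\dots,\bar x_n)\in\cS$. Proposition \ref{prop:loc} gives $\delta^cf'\in\cM\bar F$ for some $0\le c\le4\varepsilon m+4n$. Combining this with Proposition \ref{prop:ideal}(2), we obtain
\[
\delta^{b_{-1}}\Delta_{j_0}^b\,f'\in\cU\cM_{N'}\bar F,\qquad N'\ge b_{-1}-a-c\ge\alpha_{-1}m/4 .
\]

\emph{Step 3: absorbing the remaining Wronskians.} To recover $f$ we must multiply by $\prod_{j=0}^J\Delta_j^{b_j'}$, where $b'_{j_0}=b_{j_0}-b$ and $b_j'=b_j$ otherwise. Comparing weights shows that $N'=N+\sum b_j'w_j/n$. We apply Proposition \ref{prop:absorb} to one factor $\Delta_j^{r_j}$ at a time, starting with $j=0$ and leaving $j=2$ for last.

While $j=0$, the index of $\cM$ increases from $N'$. After that it does not increase, and it is at least $N+b_2w_2/n$ until we reach $j=2$. So for $j\neq2$ the index is bounded below by a positive multiple of $m$, and it exceeds $N_j$ when $m$ is large. For $j=2$ it is always at least $N=N_2$. Thus every step is allowed, and the final index is $N$. We conclude that $f\in\cU\cM_N\bar F\subseteq\bar I$.
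\end{proof}

The remaining partitions are handled by a large deviation estimate of the kind proved for finite alphabets in \cite{KW}.

\begin{proof}[Proof of Theorem \ref{thm:big}]
Suppose that $[\lambda]$ occurs in $\cN_m$ with multiplicity $\nu_\lambda>0$ and has $\ell$ rows. We saw in Step 1 that $\sum\lambda_id_i\le-1$. Hence $\sum_{i\le\ell}(d_i+1)<m$, and so $\ell=o(m)$ uniformly in $\lambda$.

The number $\nu_\lambda$ is at most $n$ times the number of monomials of degree $m$ and weight $-1$ in the coordinates of $x_1,\dots,x_\ell$. So for every $0<y<1$,
\[
\nu_\lambda\le n\,y^{-2m}\prod_{i\ge1}(1-y^{d_i+2})^{-\ell}.
\]
Thus $\nu_\lambda\le e^{o(m)}$ uniformly. The number of partitions of $m$ is also $e^{o(m)}$.

Put $\pi=\lambda/m$. Since $\sum\pi_id_i<0$, Pinsker's inequality gives
\[
\Ent(\pi)=\log E+\log(1/q)\sum\pi_id_i-\sum\pi_i\log\frac{\pi_i}{p_i}\le\log E-\frac12\Bigl(\sum|\pi_i-p_i|\Bigr)^2 .
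\]
By \eqref{eq:entropy} and Theorem \ref{thm:typical}, $\dim\cN_m/\bar I_m\le E^me^{-\eta^2m/2+o(m)}$.
\end{proof}

\begin{remark}
Lemma \ref{lem:central} uses that $W_n$ is closed under multiplication by functions, which is false for the other three series. For them we obtain only the exponent, and their exact asymptotics remain open.
\end{remark}

\section{The asymptotics of $c_m(W_n)$ and minimal varieties}\label{sec:asym}

In this section we count invariant operators and deduce Theorem \ref{thm:asym}. We then prove Corollary \ref{cor:minimal}.

\subsection{The number of invariant operators}
All graded spaces below are bounded below and have finite-dimensional components. We write $\|M\|=\sum_w(\dim M_w)q^w$, where still $q=1/(n+1)$, so that $\|\g\|=E$. Let $U$ be the enveloping algebra of $\n$. Then
\[
\|U\|^{-1}=\prod_{j\ge1}(1-q^j)^{\dim\g_j},\qquad \dim\g_j=n\binom{n+j}{n-1}.
\]
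Write $M_\n=M/\n M$. For a rational $GL_n$-module $M$, graded by the action of the Euler field, let $[M:T]$ be the multiplicity of $T$ in $M$. Thus $\dim\cN_m=[(\g^{\otimes m})_\n:T]$.

\begin{lemma}\label{lem:laplace}
Put $\gamma_n=C_n\|U\|$. If $M$ is such a $GL_n$-module and $\|M\|<\infty$, then
\[
[M\otimes\g^{\otimes m}:T]=\bigl(\gamma_n\|M\|+o(1)\bigr)\,m^{-n^2/2}E^m .
\]
\end{lemma}
\begin{proof}
Let the diagonal torus act on $t_i$ by $\zeta_i=qe^{\sqrt{-1}\,\theta_i}$. The character of $\g$ is $\chi(\zeta)=\sum\zeta_i^{-1}\prod(1-\zeta_i)^{-1}$. By Weyl's integration formula the multiplicity is
\[
\frac1{n!\,(2\pi)^n}\int_{[-\pi,\pi]^n}\chi_M(\zeta)\,\chi(\zeta)^m\Bigl(\sum\zeta_i\Bigr)\prod_{i\ne l}\Bigl(1-\frac{\zeta_i}{\zeta_l}\Bigr)\,d\theta .
\]
The character $\chi_M$ is continuous, is bounded by $\|M\|$, and equals $\|M\|$ at $\theta=0$.

The function $\chi(\zeta)/E$ has modulus $1$ only at $\theta=0$. It is the characteristic function of a vector of $n$ independent geometric variables of mean $1/n$ and variance $(n+1)/n^2$, minus an independent uniformly chosen standard basis vector. This random vector has mean zero. Its covariance matrix has eigenvalue $b=(n+1)/n^2$ on $(1,\dots,1)$ and eigenvalue $a=(2n+1)/n^2$ on the orthogonal complement.

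Rescale $\theta$ by $m^{-1/2}$ and use dominated convergence, together with the Gaussian integral $\int_{\mathbb R^n}\prod_{i<l}(\theta_i-\theta_l)^2e^{-|\theta|^2/2}d\theta=(2\pi)^{n/2}\,1!\,2!\cdots n!$. The coefficient of $\|M\|m^{-n^2/2}E^m$ is
\[
nq\,(2\pi)^{-n/2}\;1!\,2!\cdots(n-1)!\;a^{-(n^2-1)/2}\,b^{-1/2}=\gamma_n.\qedhere
\]
\end{proof}

The next lemma says that high tensor powers of $\g$ are nearly free over $U$.

\begin{lemma}\label{lem:free}
Let $\beta_k=\|(\g^{\otimes k})_\n\|/E^k$. Then $\inf_k\beta_k\le\|U\|^{-1}$.
\end{lemma}
\begin{proof}
Let $v_0=\partial_1\otimes\dots\otimes\partial_n$. The map $\n\to\g^{\otimes n}$, $\xi\mapsto\xi v_0$, is injective. Fix $N$, and put $v=v_0^{\otimes N}$ and $M=\g^{\otimes nN}$.

Suppose that $0\ne u\in U$ has PBW degree $r\le N$. Take the component of $uv$ in which exactly the first $r$ of the $N$ factors have degree greater than $-n$. It is the image of the polarized symbol of $u$ under the injection $\n^{\otimes r}\to(\g^{\otimes n})^{\otimes r}$, tensored with $v_0^{\otimes(N-r)}$. So $uv\ne0$. In particular, $u\mapsto uv$ is injective on the part $U_{\le N}$ of weight at most $N$.

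Put $M'=Uv$, so that $\|M'\|\ge q^{-nN}\|U_{\le N}\|$. For any graded $\n$-module $M''$, the space $v\otimes M''$ maps onto $(M'\otimes M'')_\n$. Therefore
\[
\|(M'\otimes M'')_\n\|\le q^{-nN}\|M''\|\le\|M'\otimes M''\|/\|U_{\le N}\| .
\]
The module $M^{\otimes r}$ has a filtration whose factors are $(M/M')^{\otimes r}$ and the modules $(M/M')^{\otimes i}\otimes M'\otimes M^{\otimes(r-i-1)}$ for $0\le i<r$. Taking coinvariants is right exact, so
\[
\beta_{nNr}\le\|U_{\le N}\|^{-1}+\bigl(1-\|M'\|/\|M\|\bigr)^r .
\]
Let $r\to\infty$ and then $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:asym}]
Fix $k$ and put $V=(\g^{\otimes k})_\n$. Lifting $V$ equivariantly gives an exact sequence
\[
0\to Y\to U\otimes V\to\g^{\otimes k}\to0
\]
of modules over $\n$ and $GL_n$. Here $\|V\|=\beta_kE^k$ and $\|Y\|=(\beta_k\|U\|-1)E^k$. In particular $\beta_k\ge\|U\|^{-1}$.

Tensor with $M=\g^{\otimes(m-k)}$ and take coinvariants. As $U\otimes V\otimes M$ is free over $U$ on $V\otimes M$, we get an exact sequence $(Y\otimes M)_\n\to V\otimes M\to(\g^{\otimes m})_\n\to0$. Hence
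\[
[V\otimes M:T]-[Y\otimes M:T]\le\dim\cN_m\le[V\otimes M:T].
\]
By Lemma \ref{lem:laplace}, all limit points of $m^{n^2/2}E^{-m}\dim\cN_m$ lie between $\gamma_n(\beta_k-\beta_k\|U\|+1)$ and $\gamma_n\beta_k$. By Lemma \ref{lem:free}, we can make $\beta_k$ arbitrarily close to $\|U\|^{-1}$. So $\dim\cN_m\sim C_nm^{-n^2/2}E^m$. Finally $c_m(W_n)=\dim\bar F_m$, and Theorem \ref{thm:big} with $I=F$ shows that $\dim\cN_m-c_m(W_n)$ is exponentially smaller than $E^m$.
\end{proof}

\subsection{Applications to subvarieties}

\begin{proof}[Proof of Corollary \ref{cor:minimal}]
A proper subvariety $\mathcal V$ of the variety generated by $W_n$ is defined by a T-ideal $I$ with $\bar I\ne0$ that contains the identities of $W_n$. Then $c_m(\mathcal V)=\dim\bar F_m/\bar I_m\le\dim\cN_m/\bar I_m$, and Theorem \ref{thm:big} applies.

For the contact algebra, consider the subvariety generated by $\barK_{2n+1}$. By Theorem \ref{thm:lower} and Proposition \ref{prop:upper}, it has the same exponent as $K_{2n+1}$. It remains to see that it is proper. By Theorem \ref{thm:exp}, the exponent of $K_{2n+1}$ exceeds those of $W_1$ and $H_{2n}$. So there are multilinear identities $f$ of $W_1$ and $g$ of $H_{2n}$ that both fail on $K_{2n+1}$. Substitute copies of $f$ in disjoint variables for the variables of $g$. The result vanishes on $\barK_{2n+1}$, because the values of $f$ lie in the ideal $\CC[t]\otimes H_{2n}$. It does not vanish on $K_{2n+1}$, because there the values of $f$ span the whole algebra.
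\end{proof}

\begin{remark}
In \'etale coordinates a multilinear Lie polynomial is a differential operator with constant coefficients. So the vector fields on any smooth affine variety of dimension $n$ have the same identities as $W_n$, and Theorem \ref{thm:asym} holds for them as well.
\end{remark}

\end{document}
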